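\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qell}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fell}{\overline{\mathbb{F}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\DIW}{D_{\IW}}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\Wfin}{W_{\mathrm{fin}}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\av}{\mathsf{av}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
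\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Zent}{\mathrm{Z}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}

\title[Wild ramification and modular coefficients]{The Arkhipov--Bezrukavnikov equivalence for wildly ramified groups and modular coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Iwahori--Whittaker category of a reductive group over $\overline{\mathbb F}_p(\!(t)\!)$ with a derived category of coherent sheaves on the Langlands dual side. The group may be wildly ramified, and the coefficient field may be $\Qell$ or $\Fell$ for any $\ell\neq p$. Only odd unitary groups with coefficients of characteristic two are left out. This removes the tameness hypothesis from a theorem of \c{C}ilo\u{g}lu and, for split groups, the bound on $\ell$ from a theorem of Bezrukavnikov--Riche. The proof is an induction on weights which rests on one non-vanishing statement for the monodromy of nearby cycles. We also answer a question of \c{C}ilo\u{g}lu by factoring Gaitsgory's central functor through representations of the inertia invariants of the dual group.
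\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The geometric Satake equivalence \cite{MV} recovers the dual group $\check G$ from sheaves on the affine Grassmannian of $G$, with coefficients in any field. For a ramified group it has a variant in which $\check G$ is replaced by its invariants $\check G^I$ under inertia \cite{Zhu,Ric16,ALRR}. At Iwahori level, Arkhipov and Bezrukavnikov \cite{AB} described the Iwahori--Whittaker sheaves of a split group, with $\Qell$-coefficients, as equivariant coherent sheaves on the Springer resolution of $\check G$.

Their theorem has been extended in two directions, each time under a hypothesis which the Satake equivalence does not need. \c{C}ilo\u{g}lu \cite{Cil} treated non-split groups with $\Qell$-coefficients, provided that they are tamely ramified. Bezrukavnikov and Riche \cite{BR} treated split groups with $\Fell$-coefficients, provided, roughly, that $\ell$ exceeds the Coxeter number. The aim of this article is to remove both hypotheses.

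Several other works are close to ours. For split groups in the Betti setting, Dhillon and Taylor \cite{DT} proved a universal monodromic version of \cite{AB}, and Taylor \cite{Tay} proved the tilting property of averaged central sheaves with integral coefficients. Dhillon, Li, Yun and Zhu \cite{DLYZ} describe affine Hecke categories of twisted loop groups by Soergel bimodules, in coefficient characteristic different from two, and announce a spectral description. Their result offers another way to compare non-split groups with split ones. For groups over $p$-adic fields, see \cite{ALWY,YZ}.

\subsection{Main result}\label{sub:main}
Let $k=\overline{\mathbb F}_p$ and $K=k(\!(t)\!)$, and let $\Lambda$ be $\Qell$ or $\Fell$ with $\ell\ne p$. Let $G$ be a connected reductive group over $K$, with an Iwahori model $\I$. We write $\Fl=\mathrm LG/\mathrm L^+\I$ for the affine flag variety and $\Hk=\mathrm L^+\I\backslash\Fl$ for the Hecke stack. The constructible side of the equivalence is the category
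$$\DIW\subset \Db_{\mathrm c}(\Fl,\Lambda)$$
of Iwahori--Whittaker sheaves, recalled in Section~\ref{sub:IW}.

For the coherent side, let $I$ be the absolute Galois group of $K$, and let $\Gamma$ be the Galois group of a finite Galois extension splitting $G$. The group $I$ acts through $\Gamma$ on the pinned dual group $\check G$ over $\Lambda$, preserving a Borel subgroup $\check B=\check U\rtimes\check T$. Trivialize the Tate twist. Let $t_\ell\colon I\to\Z_\ell$ be the tame $\ell$-adic character, and let $Q_0$ be the group of elements of $\ker t_\ell$ which die in $\Gamma$. As is customary for stacks of parameters \cite{FS}, we replace $I$ by a discrete group,
$$\Pi=t_\ell^{-1}(\Z)/Q_0 .$$
It is an extension of $\Z$ by a finite group of order prime to $\ell$, and it is dense in $I/Q_0$. Put
$$\check H=\check U\rtimes\check T^I,\qquad \cY=Z^1(\Pi,\check U)/\check H,$$
where $h\in\check H$ sends a cocycle $c$ to $\gamma\mapsto hc(\gamma)\gamma(h)^{-1}$. Our only hypothesis is the following.
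\begin{equation}\label{eq:H}\tag{H}
\text{If $\Lambda=\overline{\mathbb F}_2$, then $G_\ad$ has no factor $\Res_{K'/K}\mathrm{PU}_{2n+1}$ with $n\geq1$.}
\end{equation}

\begin{thrm}\label{thm:main}
Assume \eqref{eq:H}. There is an equivalence of categories
$$F_\IW\colon \Db\Coh(\cY)\xrightarrow{\ \sim\ }\DIW .$$
If $|\Gamma|$ is invertible in $\Lambda$, then \eqref{eq:H} holds automatically, $\cY\cong\check U^I/\check B^I$, and the equivalence reads
$$\Db\Coh^{\check G^I}\bigl(\check G^I\times^{\check B^I}\check U^I\bigr)\xrightarrow{\ \sim\ }\DIW .$$
\end{thrm}

For $\Lambda=\Qell$, the exponential identifies $\check G^I\times^{\check B^I}\check U^I$ with the Springer resolution of $\check G^{I,\circ}$. We thus obtain \cite[Theorem 1.1]{Cil} for \emph{every} reductive group. For split $G$ we obtain the modular Arkhipov--Bezrukavnikov equivalence, in its multiplicative form, for \emph{every} $\ell\neq p$, including the bad primes. The first statement also covers primes dividing $|\Gamma|$. We do not treat the case excluded by \eqref{eq:H}, local fields of mixed characteristic, or the monoidal refinement of \cite{Bez16}.

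\subsection{Strategy of the proof}
There are two steps.

\emph{Step 1: the functor.} We construct a monoidal functor $F$ from vector bundles on $\cY$ to $\Perv(\Hk)$. The method is the de-equivariantization of \cite{AB}. However, we feed it the whole action of $I$ on nearby cycles instead of the logarithm of the monodromy, in the spirit of the spectral action \cite{FS}. The invariants $\check G^I$ then appear through the geometry of $\cY$.

\emph{Step 2: full faithfulness.} The proofs in \cite{AB,Cil} go through the tilting property, the regular quotient and the theory of weights. Tameness enters there through loop rotation. We use none of these. It suffices to compare the cohomology of each line bundle $\cO(\lambda)$ on $\cY$ with its constructible counterpart, and this is immediate for dominant $\lambda$. For other $\lambda$ we find a complex which is acyclic on both sides, and which is built from $\cO(\lambda)$ and line bundles of larger weight. Descending induction concludes.

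This argument is modelled on Demazure's proof of Bott's theorem \cite{Dem}. The complexes are supported on divisors attached to simple roots, which are familiar from \cite{Bro,Bez06}. A different reduction to rank one, by localization in semisimple directions, appears in \cite{DT}.

The one geometric input is that $F$ does not kill the equation of such a divisor. We prove this by twisting nearby cycles with a unipotent Kummer sheaf of rank two. This is a first order form of the monodromic central sheaves of \cite{Bez16}, and it needs no equations for local models.

\subsection{Other results}
Let $\Zent\colon\Rep(\check G)\to\Perv(\Hk)$ be Gaitsgory's central functor \cite{Gai}, and let $\av$ denote Iwahori--Whittaker averaging. The next theorem answers \cite[Question 1.2]{Cil}, which was settled there for tori and $\mathrm{SU}_3$.

\begin{thrm}\label{thm:central}
Suppose that $|\Gamma|$ is invertible in $\Lambda$. There is an exact monoidal functor $\Zent^I\colon\Rep(\check G^I)\to\Perv(\Hk)$ with $\Zent^I\circ\Res\cong\Zent$. If $\Lambda=\Qell$, then $\av(\Zent^I(V))$ is tilting for every $V\in\Rep(\check G^I)$.
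\end{thrm}

The tilting property is here a consequence of the equivalence.

\subsection{Contents}
Sections~\ref{sec:flags} and~\ref{sec:central} concern the constructible side, and Section~\ref{sec:stack} the stack $\cY$. The functor is constructed in Section~\ref{sec:functor}. Section~\ref{sec:monodromy} proves the non-vanishing of the monodromy, and Section~\ref{sec:proof} proves the two theorems.

\section{Sheaves on twisted affine flag varieties}\label{sec:flags}

The statements labelled (a)--(e) in this section are standard. They are proved in \cite[\S\S2, 3, 5]{Cil} for arbitrary $G$ and $\Lambda=\Qell$, and in \cite[Chapter 4]{AR} and \cite{BRR} for split $G$ and modular coefficients. The proofs, which go back to \cite{AB}, rest on the Bruhat decomposition and on the fibrations $\pi_s$ below. They depend neither on the ramification nor on $\Lambda$.

\subsection{The Iwahori--Weyl group}
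The group $G$ is quasi-split. Fix a maximal split torus $S$, with centralizer $T$, whose apartment contains the alcove of $\I$. Fix a special vertex of this alcove. The Iwahori--Weyl group is then
$$W=X\rtimes\Wfin,\qquad X=X_*(T)_I=X^*(\check T^I).$$
We write $l$ for its length function, $t^\lambda\in W$ for the translation by $\lambda\in X$, and $\bar\lambda\in X$ for the image of $\lambda\in X_*(T)$. We choose the Borel subgroup so that $t^\lambda$ is the shortest element of $\Wfin t^\lambda$ when $\lambda$ is dominant.

By a \emph{simple root} we mean the image $\alpha\in X$ of a simple root of $\check G$. The simple roots are linearly independent. They correspond to the $I$-orbits of simple roots of $\check G$, and to the simple reflections $s_\alpha\colon\lambda\mapsto\lambda-\alpha^\vee(\lambda)\alpha$ of $\Wfin$. We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of simple roots. The \emph{height} of $\lambda$ is $|\lambda|=\langle2\rho,\lambda\rangle$. Simple roots have height $2$, and $|\lambda|=l(t^\lambda)\geq0$ for dominant $\lambda$.

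\subsection{Standard and costandard objects}
Let $\Delta_w,\nabla_w,\IC_w\in\Perv(\Hk)$ be the standard, costandard and simple objects, and let $\one$ be the unit for convolution.
\begin{enumerate}
\item[(a)] If $l(wy)=l(w)+l(y)$, there are associative isomorphisms $\Delta_w\star\Delta_y\cong\Delta_{wy}$ and $\nabla_w\star\nabla_y\cong\nabla_{wy}$. The object $\nabla_w$ is invertible, with inverse $\Delta_{w^{-1}}$. The classes $[\Delta_w]=[\nabla_w]$ identify the Grothendieck ring with $\Z[W]$.
\item[(b)] For a simple affine reflection $s$ there are exact sequences
$$0\to\IC_s\to\nabla_s\to\one\to0,\qquad 0\to\one\to\Delta_s\to\IC_s\to0.$$
Let $\pi_s$ be the $\mathbb P^1$-fibration from $\Fl$ to the partial flag variety of $s$. For a complex $\cF$ on $\Fl$,
\begin{gather*}
\cF\star\IC_s\cong\pi_s^*\pi_{s*}\cF[1]\cong\pi_s^!\pi_{s*}\cF[-1],\\
\pi_{s*}(\cF\star\nabla_s)\cong\pi_{s*}\cF[1],\qquad \pi_{s*}(\cF\star\Delta_s)\cong\pi_{s*}\cF[-1].
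\end{gather*}
\end{enumerate}
In particular, the functor $-\star\IC_s$ is self-adjoint.

\subsection{Wakimoto sheaves}
\begin{enumerate}
\item[(c)] There are objects $J_\lambda\in\Perv(\Hk)$, for $\lambda\in X$, with associative isomorphisms $J_\lambda\star J_\mu\cong J_{\lambda+\mu}$. For dominant $\lambda$ we have $J_\lambda=\nabla_{t^\lambda}$, compatibly with (a). We have $\End(J_\lambda)=\Lambda$ and $\Ext^1(J_\lambda,J_\lambda)=0$. Moreover $\Hom^\bullet(J_\lambda,J_\mu)=0$ unless $\mu\le\lambda$, both on $\Hk$ and on $\Fl$.
\end{enumerate}
Let $\cW\subset\Perv(\Hk)$ be the full subcategory of iterated extensions of the $J_\lambda$.
\begin{enumerate}
\item[(d)] Let $\cF\in\Perv(\Hk)$. If $\cF\star\cF'$ is perverse and isomorphic to $\cF'\star\cF$ for all $\cF'\in\Perv(\Hk)$, then $\cF\in\cW$.
\end{enumerate}
By (c), each $\cF\in\cW$ has a functorial increasing filtration with
$$\gr_n\cF=\bigoplus_{|\lambda|=n}\omega_\lambda(\cF)\otimes J_\lambda$$
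for vector spaces $\omega_\lambda(\cF)$. The category $\cW$ is closed under convolution, which is exact on it. The functor $\omega=\bigoplus_\lambda\omega_\lambda$ is exact and monoidal.

By (a), $J_\lambda$ has the same composition factors as $\Delta_{t^\lambda}$. Hence its support is the closure of the cell of $t^\lambda$, and it has rank one on that cell. By (b), $R\Gamma(\Fl,J_\lambda)\cong\Lambda[|\lambda|]$. The parity of $|\lambda|$ depends only on the connected component of $t^\lambda$, so
\begin{equation}\label{eq:coh}
H^{-n}(\Fl,\cF)\cong\bigoplus_{|\lambda|=n}\omega_\lambda(\cF)\qquad\text{functorially in }\cF\in\cW .
\end{equation}

The following relations are those of the affine braid group, cf.\ \cite{Lus}.

\begin{lem}\label{lem:braid}
Let $\alpha$ be a simple root and $s=s_\alpha$.
\begin{enumerate}
\item If $\alpha^\vee(\nu)=0$, then $J_\nu\star\nabla_s\cong\nabla_s\star J_\nu$ and $J_\nu\star\IC_s\cong\IC_s\star J_\nu$.
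\item If $\alpha^\vee(\mu)=-1$, then $J_{\mu+\alpha}\cong\nabla_s\star J_\mu\star\nabla_s$.
\item Suppose that $\alpha$ is the short simple root of a component of type $B_n$, $n\ge1$. Then $J_\alpha\cong b^{-1}\star\nabla_{s_0}\star b\star\nabla_s$, where $s_0\notin\Wfin$ is a simple affine reflection and $b=\nabla_v$ for some $v\in\Wfin$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $\nu$ is dominant. Then both sides of the first isomorphism are $\nabla_{t^\nu s}$. Conjugation by $J_\nu$ therefore fixes $\nabla_s$ and $\one$. It also fixes $\IC_s$, which is the fibre of any non-zero map $\nabla_s\to\one$.

(2) By (1) we may assume that $\lambda=\mu+\alpha$ is dominant. Then $\lambda+\mu$ is dominant as well. Put $w=t^\lambda s$. We have $l(w)=|\lambda|-1$ and $w^2=t^{\lambda+\mu}$, which has length $2l(w)$. Thus $J_\lambda\star J_\mu\cong\nabla_w\star\nabla_w$, where $\nabla_w\cong J_\lambda\star\Delta_s$. Cancelling $J_\lambda$ gives the claim.

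(3) Write the simple roots of the component as $\epsilon_i-\epsilon_{i+1}$ and $\alpha=\epsilon_n$, with reflections $s_1,\dots,s_n=s$. The weight $\epsilon_1$ is dominant, and $t^{\epsilon_1}=s_0s_1\cdots s_n\cdots s_1$ is a reduced expression. Put $b=\nabla_{s_1\cdots s_{n-1}}$ and $b'=\nabla_{s_{n-1}\cdots s_1}$. Then $J_{\epsilon_1}\cong\nabla_{s_0}\star b\star\nabla_s\star b'$. On the other hand, $J_{\epsilon_1}\cong b\star J_\alpha\star b'$ by (2).
\end{proof}

\subsection{Iwahori--Whittaker sheaves}\label{sub:IW}
Consider the Iwahori subgroup opposite to $\mathrm L^+\I$ inside the parahoric subgroup of our special vertex. Fix a generic additive character of its pro-unipotent radical, and pull back a non-trivial Artin--Schreier sheaf along it. The category $\DIW$ consists of the complexes on $\Fl$ which are equivariant against this local system.

The orbits supporting such complexes are indexed by $\Wfin\backslash W$, and the one indexed by $\Wfin w$ is dense in the orbit of $w$ under the parahoric subgroup. Denote by $\Delta_w^\IW$ and $\nabla_w^\IW$ the corresponding standard and costandard objects. They make the perverse heart of $\DIW$ a highest weight category. Put $\delta=\Delta^\IW_e\cong\nabla^\IW_e$, so that $R\End(\delta)=\Lambda$.
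\begin{enumerate}
\item[(e)] The functor $\av=\delta\star-\colon\Db_{\mathrm c}(\Hk)\to\DIW$ is t-exact. It sends $\Delta_w$ to $\Delta^\IW_w$ and $\nabla_w$ to $\nabla_w^\IW$. The object $\av(\IC_w)$ is simple if $w$ is shortest in $\Wfin w$, and is zero otherwise.
\end{enumerate}
In particular $\delta\star\IC_s=0$ and $\delta\star\nabla_s\cong\delta\cong\delta\star\Delta_s$ for a simple reflection $s\in\Wfin$. We put $\sJ_\lambda=\av(J_\lambda)$.

\begin{lem}\label{lem:IW}
\begin{enumerate}
\item The $\sJ_\lambda$ generate $\DIW$ as a triangulated category.
\item We have $R\End(\sJ_\lambda)=\Lambda$, and $\Hom^\bullet(\sJ_\lambda,\sJ_\mu)=0$ unless $\mu\le\lambda$.
\item We have $\sJ_\lambda\star\IC_{s_\alpha}=0$ if and only if $\alpha^\vee(\lambda)=0$.
\item If $g\colon J_\lambda\to J_\mu$ is non-zero, then so is $\av(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The perverse sheaf $\sJ_\lambda$ has the same composition factors as $\Delta^\IW_{t^\lambda}$. By induction on supports, the $\sJ_\lambda$ generate all simple objects.

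(2) Right convolution with $J_\nu$ is an equivalence. This gives the first claim, and it allows us to assume that $\lambda$ and $\mu$ are dominant. Both objects are then costandard. There are no morphisms unless the orbit of $\mu$ lies in the closure of the orbit of $\lambda$. This forces $\mu\le\lambda$ by \cite[Corollary 1.8]{Ric13}.

(3) One direction follows from Lemma~\ref{lem:braid}(1). For the other, the class of $\sJ_\lambda\star\IC_{s_\alpha}$ is $[\sJ_{s_\alpha\lambda}]-[\sJ_\lambda]$.

(4) We may again assume that $\lambda$ is dominant. Let $\IC_y$ be a simple quotient of the image of $g$, hence of $\nabla_{t^\lambda}$. If $ys<y$ for a simple affine reflection $s$, then $\IC_y=\pi_s^!\cF[-1]$ with $\cF$ perverse. As $\pi_{s*}\nabla_{t^\lambda}$ lies in non-positive perverse degrees, this would give $\Hom(\nabla_{t^\lambda},\IC_y)=0$. So $l(y)=0$, and we conclude by (e).
\end{proof}

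\section{Central objects}\label{sec:central}

\subsection{Geometric Satake equivalence}
Let $\Gr$ be the affine Grassmannian of $G_{\bar K}$, with loop variable $z$. Let $\Sat$ be the Satake equivalence \cite{MV}, so that $H^\bullet(\Gr,\Sat(V))=V$. The Galois action on the Satake category induces the pinned action on $\check G$, see \cite[Appendix]{Zhu} and \cite{ALRR}. For $\gamma\in I$, we write $\gamma^*V$ for the space $V$ with $g$ acting by $\gamma(g)$.

For dominant $\lambda\in X_*(T)$, let $\sN(\lambda)$ correspond to ${}^pH^0(j_{\lambda*}\Lambda[|\lambda|])$, where $j_\lambda$ is the inclusion of the orbit of $z^\lambda$. Its lowest cohomology group lies in degree $-|\lambda|$. This group is spanned by the class $u_\lambda$ which restricts to $1$ on the orbit.

We normalize the pinning so that $u_\lambda$ is a highest weight vector. This differs from the usual normalization by an $I$-invariant lift of the longest element of the Weyl group. We take $\check B$ to be the negative Borel subgroup. We identify $\sN(\lambda)$ with $\mathrm{Ind}_{\check B}^{\check G}(\lambda)$ so that evaluation at the identity, $\ev_\lambda\colon\sN(\lambda)\to\lambda$, sends $u_\lambda$ to $1$. Then the multiplication maps $m\colon\sN(\lambda)\otimes\sN(\mu)\to\sN(\lambda+\mu)$ and the natural isomorphisms $\gamma^*\sN(\lambda)\cong\sN(\gamma^{-1}\lambda)$ respect the vectors $u$.

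\subsection{Central functor}
Spread $\I$ out to a smooth affine group scheme over a pointed curve $(C,0)$, reductive away from $0$. The Beilinson--Drinfeld Grassmannian $\Gr^{\mathrm{BD}}$ over $k[\![t]\!]$ classifies torsors on $C$ trivialized away from a moving point. It is ind-proper, with geometric generic fibre $\Gr$ and special fibre $\Fl$ \cite[\S\S2--3]{Ric16}. Let $\Psi$ be its nearby cycles functor, and put $\Zent=\Psi\circ\Sat$.

The next proposition is due to Gaitsgory \cite{Gai} for split groups; see also \cite[Chapter 3]{AR} and \cite{ALWY}. We recall the argument, since we need it in our generality. The letter $c$ denotes the commutativity constraint of a category of representations.

\begin{prop}\label{prop:central}
The functor $\Zent$ is an exact monoidal functor $\Rep(\check G)\to\cW$, and $H^\bullet(\Fl,\Zent(V))=V$. Moreover:
\begin{enumerate}
\item For $\cF\in\Perv(\Hk)$ there are natural isomorphisms of perverse sheaves $\sigma_{V,\cF}\colon\Zent(V)\star\cF\to\cF\star\Zent(V)$. They are compatible with tensor products in $V$ and with convolution in $\cF\in\cW$, and $\sigma_{V,\Zent(V')}=\Zent(c_{V,V'})$.
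\item For $\gamma\in I$ there are monoidal isomorphisms $\theta_\gamma\colon\Zent(\gamma^*V)\to\Zent(V)$. They are compatible with $\sigma$ and with products in $I$, and they induce the identity on cohomology. They are trivial for $\gamma\in Q_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbb D$ be the spectrum of the integral closure of $k[\![t]\!]$ in $\bar K$. We use two results on universally locally acyclic (ULA) complexes on separated schemes of finite presentation \cite[Theorems 4.1 and 6.8]{HS}. Over $\mathbb D$, every constructible complex on the generic fibre has a unique ULA extension, functorially. Its special fibre is the complex of nearby cycles, and this operation is perverse t-exact. Over an irreducible normal base, restriction to the generic fibre is fully faithful on relatively perverse ULA complexes.

Let $\mathcal Z(V)$ be the ULA extension of $\Sat(V)$. Convolution preserves the ULA property. So the monoidal structure of $\Sat$ and the Galois action extend uniquely over $\mathbb D$. This gives the monoidal structure of $\Zent$ and the maps $\theta_\gamma$. The statements about cohomology follow from proper base change.

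Next, convolve $\mathcal Z(V)$ at the moving point with $\cF$ at the point $0$, in either order. The two results are ULA, and both have generic fibre $\Sat(V)\boxtimes\cF$. Their special fibres $\Zent(V)\star\cF$ and $\cF\star\Zent(V)$ are therefore perverse and canonically isomorphic. This defines $\sigma$. Its compatibilities with products and with $\theta_\gamma$ can be checked on the generic fibre, where they are clear. By (d), $\Zent(V)\in\cW$.

Now work over $\mathbb D\times_k\mathbb D$, which is irreducible and normal. Convolve $\mathcal Z(V)$ at the first point with $\mathcal Z(V')$ at the second, in either order. The results are ULA, and they agree with the external product where the points are distinct. Hence they are relatively perverse and canonically isomorphic. Over the diagonal, this isomorphism extends the fusion commutativity constraint. Over $\mathbb D\times\{0\}$, it is the one defining $\sigma_{V,\Zent(V')}$. Restricting to the closed point gives the last identity in (1). Here we modify both the fusion constraint and $\sigma$ by the usual sign given by the parities of connected components.

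Finally, $Q_0$ acts on $\Zent(V)$ by unipotent automorphisms, by \eqref{eq:coh}. The action is continuous and $Q_0$ has pro-order prime to $\ell$, so the action is trivial.
\end{proof}

\subsection{Highest weight arrows}
For $\mu\in X_*(T)$, the point $z^\mu$ extends to a section $e_\mu$ of $\Gr^{\mathrm{BD}}$. It is defined over the ring of integers of the field of definition of $\mu$, and its special point is $t^{\bar\mu}$ \cite[\S2]{Ric16}. If $\mu$ is conjugate to a dominant $\lambda$ under the absolute Weyl group, restriction to this section gives a map
\begin{equation}\label{eq:sp}
\Zent(\sN(\lambda))_{t^{\bar\mu}}\longrightarrow\Sat(\sN(\lambda))_{z^\mu}=\Lambda[|\lambda|],
\end{equation}
which sends the germ of $u_\lambda$ to $1$.

\begin{lem}\label{lem:hw}
For dominant $\lambda\in X_*(T)$ there is a unique morphism $f_\lambda\colon\Zent(\sN(\lambda))\to J_{\bar\lambda}$ which sends $u_\lambda$ to the canonical class $1\in H^{-|\lambda|}(\Fl,\nabla_{t^{\bar\lambda}})$. It is surjective, $\omega(f_\lambda)\neq0$, and
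$$f_\lambda\star f_\mu=f_{\lambda+\mu}\circ\Zent(m),\qquad f_\lambda\circ\theta_\gamma=f_{\gamma^{-1}\lambda}.$$
\end{lem}

\begin{proof}
The support of $\Zent(\sN(\lambda))$ has dimension at most $|\lambda|=l(t^{\bar\lambda})$. It contains $t^{\bar\lambda}$ by \eqref{eq:sp}. So $J_{\bar\lambda}$ occurs in the Wakimoto filtration. By \eqref{eq:coh} it occurs once, and all other layers have smaller height. It is therefore a quotient, and a morphism to $J_{\bar\lambda}$ is determined by its value on $u_\lambda$. This proves everything except the product formula.

For the same reason, the product formula can be tested on $u_\lambda\otimes u_\mu$. A cohomology class of lowest degree is equivariant, so it is a map from a shifted constant sheaf on the Hecke stack. Two such maps can be convolved. This product of classes is functorial and commutes with nearby cycles. On $\Gr$ it sends $(u_\lambda,u_\mu)$ to $u_\lambda\otimes u_\mu$. Under $\nabla_{t^{\bar\lambda}}\star\nabla_{t^{\bar\mu}}\cong\nabla_{t^{\bar\lambda+\bar\mu}}$ it sends $(1,1)$ to $1$. So both sides send $u_\lambda\otimes u_\mu$ to $1$.
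\end{proof}

\section{The stack of unipotent parameters}\label{sec:stack}

A representation $M$ of $\check H$ defines a vector bundle on $\cY$, which we also denote by $M$. The line bundle attached to $\lambda\in X$ is written $\cO(\lambda)$. The universal cocycle gives isomorphisms of vector bundles $\tau_\gamma\colon\gamma^*M\to M$ for $\gamma\in\Pi$.

The group $\Pi$ has no cohomology in degrees $\geq2$ on $\Lambda$-vector spaces. So the affine scheme $Z^1(\Pi,\check U)$ is smooth. The weights of $\check T^I$ on its coordinate ring are $\geq0$, and the weight $0$ part consists of the constants. Hence $Z^1(\Pi,\check U)$ is an affine space, which the cocharacter $2\rho$ of $\check T^I$ contracts to the trivial cocycle.

\begin{lem}\label{lem:Y}
\begin{enumerate}
\item We have $\Db(\Vect(\cY))=\Db\Coh(\cY)$, and the $\cO(\lambda)$ generate this triangulated category.
\item We have $R\Gamma(\cY,\cO)=\Lambda$, and $R\Gamma(\cY,\cO(\lambda))=0$ unless $\lambda\le0$.
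\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $Z^1(\Pi,\check U)$ is smooth and affine, every equivariant coherent sheaf has a finite resolution by equivariant vector bundles. In the module of sections of a non-zero bundle, choose a weight vector of least height. It is $\check U$-invariant. It does not vanish at the trivial cocycle, hence vanishes nowhere by the contraction. So it spans a subbundle $\cO(\lambda)$, and we conclude by induction on the rank.

(2) The cohomology is computed by the weight $-\lambda$ part of the Hochschild complex $\cO(Z^1(\Pi,\check U))\otimes\cO(\check U)^{\otimes\bullet}$. All weights of this complex are $\geq0$, and its weight $0$ part computes $\Lambda$.
\end{proof}

\begin{lem}\label{lem:slice}
Let $U$ be $\check U$, or its intersection with an $I$-stable standard Levi subgroup. Suppose that $U^I$ is smooth. Let $\Sigma$ be an affine space with an action of $U^I\rtimes\check T^I$, contracted to the origin by $2\rho$. Let $\Sigma\to Z^1(\Pi,U)$ be an equivariant map which induces an isomorphism $T_0\Sigma\to H^1(\Pi,\Lie U)$. Then
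$$\Sigma/(U^I\rtimes\check T^I)\longrightarrow Z^1(\Pi,U)/(U\rtimes\check T^I)$$
is an isomorphism.
\end{lem}

\begin{proof}
The map $U\times^{U^I}\Sigma\to Z^1(\Pi,U)$ is a $\Gm$-equivariant map between smooth affine schemes, each contracted to a point. It is an isomorphism on the tangent spaces at these points, because $\Lie U/(\Lie U)^I$ is the space of coboundaries. Both coordinate rings are positively graded polynomial rings on the cotangent spaces. So the map is an isomorphism.
\end{proof}

\begin{cor}\label{cor:springer}
If $|\Gamma|$ is invertible in $\Lambda$, then $\cY\cong\check U^I/\check B^I$, compatibly with the maps to the classifying stack of $\check G$.
\end{cor}

\begin{proof}
The group $\check U^I$ is smooth, and $H^1(\Pi,\Lie\check U)=\Hom(\Z,(\Lie\check U)^I)$. Apply Lemma~\ref{lem:slice} to $\Sigma=\check U^I$, with $u$ mapping to the cocycle $\gamma\mapsto u^{t_\ell(\gamma)}$.
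\end{proof}

\section{Coherent functor}\label{sec:functor}

\subsection{De-equivariantization}
Let $H$ be an affine group scheme of finite type over $\Lambda$. We call an exact monoidal functor $\Phi\colon\Rep(H)\to\cW$ \emph{admissible} if $\omega\Phi$ is symmetric monoidal. We call a morphism $g\colon\Phi(M)\to\Phi(M')$ \emph{symmetric} if
$$\Phi(c_{M',N})\circ(g\star1)=(1\star g)\circ\Phi(c_{M,N})\qquad\text{for all }N\in\Rep(H).$$
Part (1) of the next proposition is the construction of \cite{AB}, cf.\ \cite[Proposition 6.3.5]{AR}.

\begin{prop}\label{prop:deeq}
Let $\Phi$ be admissible.
\begin{enumerate}
\item There is a commutative $H$-algebra $A$ such that symmetric morphisms $\Phi(M)\to\Phi(M')$ correspond to equivariant $A$-linear maps $M\otimes A\to M'\otimes A$, compatibly with composition and tensor products. On these morphisms, $\omega$ is given by the fibre at a point $y\in(\Spec A)(\Lambda)$.
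\item Let $Y$ be a quasi-affine $H$-scheme of finite type. Let $\cO(Y)\to A$ be an equivariant algebra map under which $y$ lands in $Y\subset\Spec\cO(Y)$. Then the resulting functor $M\otimes\cO_Y\mapsto\Phi(M)$ extends uniquely to an exact monoidal functor $\Phi'\colon\Vect^H(Y)\to\cW$, and $\omega\Phi'$ is symmetric monoidal.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The objects of $\Rep(H)$, with symmetric morphisms between their images, form a rigid symmetric monoidal category $\mathcal C$. The functor $M\mapsto\Hom_{\mathcal C}(\one,M)$ is lax symmetric monoidal. It is left exact, because $\Phi$ is exact and the symmetry condition can be tested after an embedding. So it has the form $M\mapsto(M\otimes A)^H$, where the commutative algebra $A$ is its value on the ind-object $\cO(H)$. The first claim follows by rigidity. As $\Lambda$ is algebraically closed, the fibre functor $\omega\Phi$ is isomorphic to the forgetful functor. Its monoidal extension $\omega$ to $\mathcal C$ is then given by an algebra map $A\to\Lambda$.

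(2) Let $\mathcal A\subset\Vect^H(Y)$ be the full subcategory of the bundles $M\otimes\cO_Y$. Every equivariant coherent sheaf is a quotient of such a bundle. Hence $D^-\Coh^H(Y)$ is the quotient of $K^-(\mathcal A)$ by the acyclic complexes \cite[Proposition 13.2.2]{KS}.

Let $\cE_\bullet\in K^-(\mathcal A)$ be a resolution of a vector bundle $\cE$, possibly zero. Then $\omega\Phi(\cE_\bullet)$ is the fibre of $\cE_\bullet$ at $y$, which has homology only in degree $0$. So the same holds for $\gr\Phi(\cE_\bullet)$. Each term of $\Phi(\cE_\bullet)$ is finitely filtered. Therefore $\Phi(\cE_\bullet)$ has homology only in degree $0$, this homology lies in $\cW$, and its image under $\omega$ is the fibre of $\cE$ at $y$.

The case $\cE=0$ shows that $\Phi$ descends to $D^-\Coh^H(Y)$. The general case shows that it restricts to an exact functor $\Phi'\colon\Vect^H(Y)\to\cW$. This functor is monoidal, since tensor products of resolutions are resolutions and convolution is exact on $\cW$. Uniqueness and the symmetry of $\omega\Phi'$ follow by presenting a bundle as a cokernel in $\mathcal A$.
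\end{proof}

For the same reason, a natural transformation between exact functors on $\Vect^H(Y)$ may be defined, and its properties checked, on $\mathcal A$.

\subsection{Construction of the functor}
Using $\sigma$, we define an exact monoidal functor
$$\Phi_0\colon\Rep(\check G\times\check T^I)\to\cW,\qquad V\boxtimes\lambda\mapsto\Zent(V)\star J_\lambda .$$
The maps $\theta_\gamma\star1$ form a monoidal isomorphism $\Phi_0\circ\gamma^*\to\Phi_0$, again denoted by $\theta_\gamma$.

\begin{lem}\label{lem:symmetric}
The morphisms $f_\lambda$ and $\theta_\gamma$ are symmetric, and $\Phi_0$ is admissible.
\end{lem}

\begin{proof}
It suffices to test symmetry against $N=V'\in\Rep(\check G)$ and against $N=\bar\mu$ with $\mu\in X_*(T)$ dominant, since the latter characters generate $X$. In the first case, symmetry follows from the naturality of $\sigma_{V',-}$ and Proposition~\ref{prop:central}(1). In the second case, it follows for $\theta_\gamma$ from Proposition~\ref{prop:central}(2).

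For $f_\lambda$ and $N=\bar\mu$, identify $J_{\bar\lambda}\star J_{\bar\mu}$ and $J_{\bar\mu}\star J_{\bar\lambda}$ with $J_{\bar\lambda+\bar\mu}$. Lemma~\ref{lem:hw} and the commutativity of $m$ give
$$f_\lambda\star f_\mu=(f_\mu\star f_\lambda)\circ\sigma_{\sN(\lambda),\Zent(\sN(\mu))}=(1\star f_\lambda)\circ\sigma_{\sN(\lambda),J_{\bar\mu}}\circ(1\star f_\mu).$$
Cancelling the epimorphism $1\star f_\mu$ gives the required identity.

For admissibility, we must check that $\omega\Phi_0(c_{M,N})$ is the flip. This is clear for two characters. Consider next $V$ and $\bar\mu$, with $\mu$ dominant. Since $f_\mu$ is symmetric, the map $J_{\bar\mu}\star\Zent(V)\to\Zent(V)\star J_{\bar\mu}$ is a quotient of $\sigma_{\sN(\mu),\Zent(V)}$. By naturality, its effect on a layer $J_\kappa$ of $\Zent(V)$ is a quotient of $\sigma_{\sN(\mu),J_\kappa}$. Using again that $f_\mu$ is symmetric, we see that this is the canonical isomorphism $J_{\bar\mu}\star J_\kappa\cong J_\kappa\star J_{\bar\mu}$. This settles the case of $V$ and any character.

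Finally, $\Zent(c_{V,V'})=\sigma_{V,\Zent(V')}=\sigma_{V',\Zent(V)}^{-1}$ respects the filtration of each of the two factors. Its associated graded is thus the direct sum of the maps induced by the $\sigma_{V,\gr_n\Zent(V')}$, which we have just computed.
\end{proof}

\begin{prop}\label{prop:F}
There is an exact monoidal functor $F\colon\Vect(\cY)\to\cW$ with $F(V\otimes\cO(\lambda))\cong\Zent(V)\star J_\lambda$, monoidally in $V\in\Rep(\check G)$ and $\lambda\in X$. Under this isomorphism, $F(\tau_\gamma)=\theta_\gamma$ for $\gamma\in\Pi$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:deeq} to $\Phi_0$ and to $Y=\check G/\check U=(\check G\times\check T^I)/\check H$. We have
$$\cO(Y)=\bigoplus_{\lambda\text{ dominant}}\sN(\lambda)\boxtimes(-\bar\lambda).$$
The symmetric morphisms $f_\lambda\star J_{-\bar\lambda}$ define an equivariant map $\cO(Y)\to A$. It is an algebra map by Lemma~\ref{lem:hw}. The open subset $Y\subset\Spec\cO(Y)$ is the locus where none of the summands vanishes identically. It contains the image of $y$, because $\omega(f_\lambda)\ne0$. We obtain an admissible functor $\Phi_1\colon\Rep(\check H)\to\cW$ extending $\Phi_0$, with $\Phi_1(\ev_\lambda)=f_\lambda$.

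An $\check H$-linear map between representations of $\check G\times\check T^I$ is a sum of composites
$$M\to M'\otimes\bigl(\sN(\lambda)\boxtimes(-\bar\lambda)\bigr)\xrightarrow{1\otimes\ev_\lambda}M',$$
in which the first arrow is $\check G\times\check T^I$-linear. By Lemma~\ref{lem:hw}, $\theta_\gamma$ is natural for such maps. So it extends to a monoidal isomorphism $\Phi_1\circ\gamma^*\to\Phi_1$. Its components are symmetric, since every representation of $\check H$ is a quotient of one of $\check G\times\check T^I$.

Let $A_1$ be the algebra attached to $\Phi_1$. Then $\theta_\gamma$ gives natural monoidal isomorphisms $\gamma^*M\otimes A_1\to M\otimes A_1$. By Tannaka duality, they are given by an element $c(\gamma)\in\check H(A_1)$. This element lies in $\check U(A_1)$, because $\theta_\gamma$ is the identity on the $J_\lambda$. By Proposition~\ref{prop:central}(2), $c$ is a cocycle on $\Pi$. The $\check H$-equivariance of the above isomorphisms says that the resulting map
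$$\Spec A_1\to Z^1(\Pi,\check U)$$
is $\check H$-equivariant. Its target is affine, so Proposition~\ref{prop:deeq}(2) applies and yields $F$.
\end{proof}

An exact functor from an exact category to a stable $\infty$-category extends uniquely to the bounded derived category \cite[\S7.4]{BCKW}. By Lemma~\ref{lem:Y}(1), the functor $\av\circ F$ therefore extends to
$$F_\IW\colon\Db\Coh(\cY)\to\DIW .$$
By uniqueness, there are isomorphisms of exact functors
\begin{equation}\label{eq:module}
F_\IW(-\otimes\cE)\cong F_\IW(-)\star F(\cE)\qquad\text{for }\cE\in\Vect(\cY).
\end{equation}

\subsection{A reduction}
For $\cE\in\Db\Coh(\cY)$, let $C(\cE)$ be the cone of the map
$$R\Gamma(\cY,\cE)\to R\Hom(\delta,F_\IW(\cE)).$$
By Lemmas~\ref{lem:IW}(2) and~\ref{lem:Y}(2),
\begin{equation}\label{eq:bound}
C(\cO(\lambda))=0\quad\text{unless}\quad\lambda<0 .
\end{equation}

\begin{lem}\label{lem:reduction}
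The functor $F_\IW$ is an equivalence if and only if $C(\cO(\lambda))=0$ for all $\lambda<0$. This condition holds for $G$ if and only if it holds for $G_\ad$.
\end{lem}

\begin{proof}
By \eqref{eq:module} and \eqref{eq:bound}, the condition says that $F_\IW$ is fully faithful on shifts of line bundles. The first claim now follows from Lemmas~\ref{lem:Y}(1) and~\ref{lem:IW}(1).

Use the same $\Gamma$, $\Pi$ and Whittaker datum for $G$ and $G_\ad$. The map $\phi\colon\Fl\to\Fl_\ad$ restricts to a universal homeomorphism from each connected component onto a connected component \cite[Corollary A.4]{ALRR}. So $\phi_*$ is fully faithful on the neutral component. It commutes with convolution, and it preserves $\delta$ and Wakimoto sheaves. By proper base change it intertwines the central functors, along restriction to the dual group of $G_\ad$, together with $\sigma$, $\theta_\gamma$ and $f_\lambda$. The functor $F$ was built from these data. Hence $\phi_*$ intertwines the two functors $F_\IW$ along pullback by $\cY_\ad\to\cY$. The simple roots of the two groups span the same lattice. For $\lambda$ in this lattice, the pullback is an isomorphism on $R\Gamma(\cO(\lambda))$, by the proof of Lemma~\ref{lem:Y}(2).
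\end{proof}

Let $G_{\mathrm{sc}}$ be the simply connected cover of $G_\ad$, with maximal torus $T_{\mathrm{sc}}$. By the lemma, we may replace $G$ by
\begin{equation}\label{eq:plus}
(G_{\mathrm{sc}}\times T_{\mathrm{sc}})/Z(G_{\mathrm{sc}}),
\end{equation}
where the centre is embedded antidiagonally. Both this group and its dual have simply connected derived groups. Its maximal torus is isomorphic to $T_{\mathrm{sc}}\times T_\ad$. So $X_*(T)$ is a permutation module, $\check T^I$ is a torus, and the fundamental coweights lift $I$-equivariantly to $X_*(T)$.

\section{Non-vanishing of the monodromy}\label{sec:monodromy}

In this section $G$ has the form \eqref{eq:plus} and satisfies \eqref{eq:H}.

\subsection{The divisor of a simple root}\label{sub:divisor}
Fix an $I$-orbit $a$ of simple roots of $\check G$. Let $\alpha\in X$ be its image, and put $s=s_\alpha$. Let $\check P=\check U_P\rtimes\check L\supset\check B$ be the corresponding parabolic subgroup, and put $\check U_L=\check U\cap\check L$.

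The derived group $\check L_{\mathrm{der}}$ is a product of copies of $\mathrm{SL}_{d+1}$, permuted transitively by $I$, with $d=1$ or $d=2$. If $d=2$, the stabilizer of a factor acts on it by the pinned involution, and $\alpha$ is the short simple root of a component of type $B_n$. This case arises only from odd unitary factors. Thus \eqref{eq:H} says that $d$ is invertible in $\Lambda$. We have $\alpha^\vee=d\sum_{\beta\in a}\beta^\vee$, and $\alpha^\vee(X)=d\Z$.

The group $\check L_{\mathrm{der}}^I$ is $\mathrm{SL}_2$ if $d=1$ and $\mathrm{SO}_3$ if $d=2$. The group $L'=\check L_{\mathrm{der}}^I\cdot\check T^I$ is reductive of semisimple rank one, with root $\alpha$ and Borel subgroup $B'=\check U_L^I\rtimes\check T^I$.

\begin{lem}\label{lem:rankone}
There is an isomorphism $Z^1(\Pi,\check U_L)/(\check U_L\rtimes\check T^I)\cong\mathbb A^1/B'$, where $B'$ acts on $\mathbb A^1$ by $-\alpha$ and the origin is the trivial cocycle.
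\end{lem}

\begin{proof}
Let $U_1$ be a factor of $\check U_L$, and let $\Pi_1\subset\Pi$ be its stabilizer. Let $U'$ be the product of the $\Pi$-conjugates of $U_1^{\Pi_1}\cong\mathbb G_{\mathrm a}$. It is a vector group containing $\check U_L^I$. The group $\Pi$ acts on it as on $\Lambda[\Pi/\Pi_1]$, and $\check T^I$ acts by $-\alpha$. If $d=1$, then $U'=\check U_L$. If $d=2$, then $\Lie\check U_L/\Lie U'$ is induced from two copies of a non-trivial quadratic character of $\Pi_1$, so it has no cohomology. In both cases
$$H^1(\Pi,\Lie\check U_L)=H^1(\Pi,\Lie U')=\Hom(\Pi_1,\Lambda)\cong\Lambda .$$
Apply Lemma~\ref{lem:slice} to a line in $Z^1(\Pi,U')$ complementary to the coboundaries.
\end{proof}

The projection $\check U\to\check U_L$ thus gives a map $\cY\to\mathbb A^1/B'$. Representations of $B'$ pull back to vector bundles on $\cY$. For a representation of $\check L$, this agrees with the bundle defined through $\check H$. The coordinate on $\mathbb A^1$ pulls back to a morphism
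$$x\colon\cO(\alpha)\to\cO .$$
It is non-zero, because $\check U\to\check U_L$ has an equivariant section. Its zero locus is therefore a Cartier divisor, namely
\begin{equation}\label{eq:D}
D=Z^1(\Pi,\check U_P)/(\check U_P\rtimes B').
\end{equation}

\begin{prop}\label{prop:nonzero}
The morphism $F(x)\colon J_\alpha\to J_0$ is non-zero.
\end{prop}

The proof occupies the rest of this section. Choose $\tilde\alpha\in a$. Let $I'\subset I$ be its stabilizer and $K'$ the fixed field, with ring of integers $O'$ and normalized valuation $v'$. Let $t'_\ell\colon I'\to\Z_\ell$ be the tame $\ell$-adic character of $K'$.

Let $\varpi\in X_*(T)^{I'}$ lift the fundamental coweight attached to $\tilde\alpha$. Then $\varpi-s\varpi$ is a sum of $d$ elements of $a$. Put $V=\sN(\varpi)$ and $n=|\varpi|$. The sheaf $\Sat(V)$ is defined over $K'$, and $I'$ acts on $\Zent(V)$ through the maps $\theta_\gamma$.

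Let $V'$ be the quotient $\check P$-module of $V$ whose weights lie in $\varpi-\Z_{\geq0}a$. It is a $(d+1)$-dimensional representation of $\check L$, on which a single factor $\mathrm{SL}_{d+1}$ acts non-trivially. The quotient $\Zent'=F(V')$ of $\Zent(V)$ has layers $J_{\bar\varpi-j\alpha}$ for $0\le j\le d$.

\begin{lem}\label{lem:trivial}
Suppose that $F(x)=0$. Then every $\gamma\in I'$ with $t_\ell(\gamma)\in\Z$ acts trivially on $\Zent'$.
\end{lem}

\begin{proof}
The element $\gamma$ fixes the weights of $V'$ and acts trivially on the relevant factor $\mathrm{SL}_{d+1}$. So $\gamma^*V'=V'$, and $\gamma$ acts on $\Zent'$ by $F(\tau_\gamma)$. At a cocycle $c$, the automorphism $\tau_\gamma$ of $V'$ is the action of the image of $c(\gamma)$ in $\check U_L$. By \eqref{eq:D} it is the identity along $D$. Hence $\tau_\gamma-1$ factors through $x\otimes1_{V'}$, which $F$ kills.
\end{proof}

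\subsection{A torsor on the Beilinson--Drinfeld Grassmannian}

\begin{lem}\label{lem:torsor}
There are a $\Gm$-torsor $\pr\colon E\to\Gr^{\mathrm{BD}}$ and an invertible function $\varphi$ on the generic fibre of $E$ with the following property. For $\mu\in\{\varpi,s\varpi\}$, let $y_\mu\in E(O')$ lift the section $e_\mu$. Then
$$v'(\varphi(y_\varpi))-v'(\varphi(y_{s\varpi}))=\pm d .$$
\end{lem}

\begin{proof}
As $G_{\mathrm{der}}$ is simply connected, there is a character of $T$ which pairs to $1$ with $\tilde\alpha$ and to $0$ with the other simple coroots of $G_{\bar K}$. Let $\chi$ be its restriction to $S$. The torus $S$ extends to a split subtorus of $\I$, whose special fibre maps isomorphically onto the reductive quotient of $\I_k$. So $\chi$ defines a character of $\I_k$.

A point of $\Gr^{\mathrm{BD}}$ includes a torsor on $C$. Restrict this torsor to $0\in C$ and push it out along $\chi$. This defines $E$. Over the generic fibre, the moving point differs from $0$, so $E$ is trivialized. This defines $\varphi$.

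For $\mu\in X_*(T)$, let $\nu(\mu)\in\mathbb Q$ be the valuation of $\varphi$ along a lift of $e_\mu$, normalized so that $t$ has valuation $1$. The function $\nu$ is $I$-invariant. It is additive, because the sections $e_\mu$ come from the Beilinson--Drinfeld Grassmannian of $T$, a group over which $E$ and $\varphi$ are multiplicative. For the group $\Gm$, the section $e_1$ is the line bundle of the moving point, whose canonical section has a simple zero when that point meets $0$. Hence $\nu=\pm\langle\chi,-\rangle$ on $X_*(S)$.

The sum of the $[K':K]$ elements of $a$ lies in $X_*(S)$ and pairs to $1$ with $\chi$. So $\nu$ takes the constant value $\pm1/[K':K]$ on $a$. The lemma follows, as $K'/K$ is totally ramified.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nonzero}}
Let $\mathcal K$ be the rank two local system on $\Gm$ which is the extension of $\Lambda$ by $\Lambda$ given by the Kummer class. Take nearby cycles on $E$ and put
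$$\widetilde{\Zent}=\Psi\bigl(\pr^*\Sat(V)\otimes\varphi^*\mathcal K\bigr).$$
Up to a shift, this is a perverse sheaf. It is an $I'$-equivariant extension of $\pr^*\Zent(V)$ by itself.

\emph{Passing to the quotient.} Let $\kappa$ be a weight of $\check T^I$ on $\ker(V\to V')$, and let $\kappa'$ be a weight on $V'$. Then $\kappa'\not\le\kappa$. Since $\pr_*\Lambda$ is an extension of $\Lambda[-1]$ by $\Lambda$, (c) gives
$$\Hom^\bullet(\pr^*J_\kappa,\pr^*J_{\kappa'})=0 .$$
So the layers $\pr^*J_\kappa$ assemble into a canonical subobject of $\widetilde{\Zent}$. The quotient $\widetilde{\Zent}'$ is an $I'$-equivariant extension of $\pr^*\Zent'$ by itself.

\emph{Stalks.} Let $\mu\in\{\varpi,s\varpi\}$. The weight $\bar\mu$ has multiplicity one in $V$, and $l(t^{\bar\mu})=n$. As the support of $\Zent(V)$ has dimension $n$, no layer other than $J_{\bar\mu}$ has a non-zero stalk at $t^{\bar\mu}$. So $\Zent(V)$ and $\Zent'$ have the same stalk there. By \eqref{eq:sp}, it is the line spanned by the germ of $u_\varpi$, and the map \eqref{eq:sp} is an isomorphism.

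By the five lemma, restriction to the section $y_\mu$ then identifies the stalk of $\widetilde{\Zent}'$ at the special point of $y_\mu$ with $\varphi(y_\mu)^*\mathcal K[n]$, equivariantly for $I'$. On this extension of $\Lambda$ by $\Lambda$, the operator $\gamma-1$ maps the quotient to the subobject by the scalar $v'(\varphi(y_\mu))\,t'_\ell(\gamma)$.

\emph{Conclusion.} Suppose that $F(x)=0$. Since $t_\ell^{-1}(\Z)$ is dense in $I$, it contains an element $\gamma\in I'$ with $t'_\ell(\gamma)\in\Z_\ell^\times$. By Lemma~\ref{lem:trivial}, the endomorphism $\gamma-1$ of $\widetilde{\Zent}'$ factors as
$$\widetilde{\Zent}'\twoheadrightarrow\pr^*\Zent'\xrightarrow{\ \psi\ }\pr^*\Zent'\hookrightarrow\widetilde{\Zent}' .$$
The map $\pr$ is smooth with connected fibres, so $\psi$ comes from an endomorphism of $\Zent'$. It acts on the stalk at $t^{\bar\mu}$ by $v'(\varphi(y_\mu))\,t'_\ell(\gamma)$.

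By \eqref{eq:coh}, $H^{-n}(\Fl,\Zent')$ is the line spanned by $u_\varpi$. This class has a non-zero germ at both points, so $\psi$ acts on the two stalks by the same scalar. Lemma~\ref{lem:torsor} now gives $d\cdot t'_\ell(\gamma)=0$ in $\Lambda$. This is a contradiction, as $d$ is invertible.\qed

\section{Proof of the equivalence}\label{sec:proof}

In the first two subsections we keep the assumptions and notation of Section~\ref{sub:divisor}. We define a representation $M$ of $B'$ as follows.
\begin{itemize}
\item If $d=1$, let $M$ be a character $\mu\in X$ with $\alpha^\vee(\mu)=-1$.
\item If $d=2$, let $M$ be the Borel subalgebra of $\mathfrak{so}_3$ preserved by $B'$. It has weights $0$ and $\mu=-\alpha$.
\end{itemize}
In both cases the lowest weight $\mu$ of $M$ satisfies $\alpha^\vee(\mu)=-d$. Put
$$\mathcal S=M\otimes\cO_D=\operatorname{Cone}\bigl(1\otimes x\colon M\otimes\cO(\alpha)\to M\bigr).$$
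We will show that suitable twists of $\mathcal S$ are acyclic on both sides.

\subsection{The coherent side}

\begin{lem}\label{lem:cohvanish}
If $V\in\Rep(\check G)$ and $\alpha^\vee(\nu)=0$, then $R\Gamma(\cY,\mathcal S\otimes V\otimes\cO(\nu))=0$.
\end{lem}

\begin{proof}
By \eqref{eq:D}, there is a fibration $D\to Z^1(\Pi,\check U_P)/(\check U_P\rtimes L')$ with fibre $L'/B'=\mathbb P^1$. The bundles $V$ and $\cO(\nu)$ are pulled back from its base. On the fibres, $M$ is $\cO_{\mathbb P^1}(-1)^{\oplus d}$. Indeed, for $d=2$ the module $M$ is the standard representation of the covering group $\mathrm{SL}_2$ twisted by $-\alpha/2$. So the pushforward to the base vanishes.
\end{proof}

\subsection{The constructible side}
Put $\cT=F_\IW(M)$. If $d=1$, then $\cT=\sJ_\mu$. If $d=2$, there is an exact sequence
\begin{equation}\label{eq:T}
0\to\sJ_{-\alpha}\to\cT\to\sJ_0\to0 .
\end{equation}

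\begin{lem}\label{lem:nonsplit}
If $d=2$, the sequence \eqref{eq:T} does not split.
\end{lem}

\begin{proof}
Let $V$ be a representation of $\check G$ which restricts to the standard representation of a factor $\mathrm{SL}_{2n+1}$ of the derived group meeting $a$. As a $\check P$-module, it is filtered by characters of $\check L$ and one three-dimensional representation of $\check L$. The latter restricts to $L'$ as $\mathfrak{so}_3\otimes\nu$, with $\alpha^\vee(\nu)=0$.

By centrality, $\av(\Zent(V))\star\IC_s\cong\delta\star\IC_s\star\Zent(V)=0$. By Lemma~\ref{lem:IW}(3), the one-dimensional layers are also killed by $-\star\IC_s$. So the three-dimensional layer is killed too, and $F_\IW(\mathfrak{so}_3)\star\IC_s=0$ by Lemma~\ref{lem:braid}(1). As $M\otimes M\otimes\alpha\cong\mathfrak{so}_3\oplus\Lambda$, we obtain
$$F_\IW(M\otimes M\otimes\cO(\alpha))\star\IC_s=0 .$$
If \eqref{eq:T} were split, then \eqref{eq:module} would give
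$$F_\IW(M\otimes M\otimes\cO(\alpha))\cong\cT\star F(M\otimes\cO(\alpha))\cong(\cT\star J_\alpha)\oplus\cT .$$
This has $\sJ_{-\alpha}$ as a direct summand, contradicting Lemma~\ref{lem:IW}(3).
\end{proof}

\begin{lem}\label{lem:iso}
There is an isomorphism $\cT\star J_\alpha\cong\cT\star\nabla_s$.
\end{lem}

\begin{proof}
For $d=1$ this follows from Lemma~\ref{lem:braid}(2) and $\delta\star\nabla_s\cong\delta$.

Let $d=2$, and take $b$ and $s_0$ as in Lemma~\ref{lem:braid}(3). Then $\sJ_0\cong\delta\star b$ and $\sJ_{-\alpha}\cong\delta\star\Delta_{s_0}\star b$. By Lemma~\ref{lem:nonsplit}, the object $\cT_0=\cT\star b^{-1}$ is the fibre of a non-zero map
$$\eta\colon\delta\to\delta\star\Delta_{s_0}[1].$$
Write $\pi=\pi_{s_0}$. Since $\Hom(\delta,\delta[1])=0$, the composite of $\eta$ with
$$\delta\star\Delta_{s_0}[1]\to\delta\star\IC_{s_0}[1]=\pi^!\pi_*\delta$$
is non-zero. By adjunction, $\pi_*\eta\ne0$.

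By (b), $\pi_*\eta$ is an endomorphism of $\pi_*\delta$. This object is a shifted rank one local system on an orbit, extended by zero, so its endomorphisms are scalars. Hence $\pi_*\eta$ is invertible and $\pi_*\cT_0=0$. By (b) again, $\cT_0\star\nabla_{s_0}\cong\cT_0$. Therefore
$$\cT\star J_\alpha\cong\cT_0\star\nabla_{s_0}\star b\star\nabla_s\cong\cT_0\star b\star\nabla_s=\cT\star\nabla_s .\qedhere$$
\end{proof}

\begin{prop}\label{prop:singular}
There is an isomorphism $F_\IW(\mathcal S)\cong\cT\star\IC_s[1]$.
\end{prop}

\begin{proof}
We first show that $\Hom(\cT\star\IC_s,\cT)=0$. By Lemma~\ref{lem:braid}(1), we may replace $\cT$ by $\cT\star J_\nu$ with $\alpha^\vee(\nu)=0$. Choose $\nu$ so that $\mu+\nu$ is antidominant. By Lemma~\ref{lem:IW}(3),
$$\pi_{s*}(\cT\star J_\nu)\cong\pi_{s*}\sJ_{\mu+\nu}\cong\pi_{s!}\Delta^\IW_{t^{\mu+\nu}} .$$
The map $\pi_s$ sends each orbit onto its image either isomorphically or with fibre $\mathbb A^1$. So this complex is a shifted local system on an orbit, extended by zero, and it has no self-extensions of degree $-1$. The vanishing follows from (b) by adjunction.

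By Lemma~\ref{lem:iso}, we may view $g=F_\IW(1\otimes x)$ as a map $\cT\star\nabla_s\to\cT$. Consider the triangle
$$\cT\star\IC_s\to\cT\star\nabla_s\xrightarrow{\ \mathrm{can}\ }\cT .$$
The vanishing just proved gives $g=h\circ\mathrm{can}$ for some $h\in\End(\cT)$. It remains to show that $h$ is invertible.

By Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:IW}(4), $F_\IW(x)\neq0$. If $d=1$, then $g\cong F_\IW(x)\star J_\mu$ is non-zero and $\End(\cT)=\Lambda$, so we are done.

Let $d=2$. By Lemma~\ref{lem:IW}(2), $h$ preserves the sequence \eqref{eq:T} and acts on its ends by scalars. These scalars agree, because the sequence does not split. The composite of $g$ with $\cT\to\sJ_0$ equals
$$\cT\star J_\alpha\twoheadrightarrow\sJ_\alpha\xrightarrow{F_\IW(x)}\sJ_0,$$
which is non-zero. So the common scalar is non-zero, and $h$ is invertible.
\end{proof}

\begin{cor}\label{cor:vanish}
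If $V\in\Rep(\check G)$ and $\alpha^\vee(\nu)=0$, then $C(\mathcal S\otimes V\otimes\cO(\nu))=0$.
\end{cor}

\begin{proof}
The object $\IC_s$ commutes with $\Zent(V)$ and with $J_\nu$. By Proposition~\ref{prop:singular} and \eqref{eq:module}, $F_\IW(\mathcal S\otimes V\otimes\cO(\nu))$ therefore has the form $\cF\star\IC_s$. Now
$$R\Hom(\delta,\cF\star\IC_s)=R\Hom(\delta\star\IC_s,\cF)=0 .$$
The coherent side vanishes by Lemma~\ref{lem:cohvanish}.
\end{proof}

\subsection{Induction on weights}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma~\ref{lem:reduction}, we may assume that $G$ has the form \eqref{eq:plus}, and we must show that $C(\cO(\lambda))=0$ for all $\lambda$. Suppose not. By \eqref{eq:bound}, every counterexample has negative height, so we may choose a counterexample $\lambda$ of maximal height. It is not dominant. Pick a simple root $\alpha$ with $\alpha^\vee(\lambda)<0$, and write $\alpha^\vee(\lambda)=-rd$ with $r\geq1$.

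Let $\varpi$ be as in Section~\ref{sec:monodromy}, so that $\alpha^\vee(\bar\varpi)=d$. Put
$$V=(\sN(\varpi)^*)^{\otimes(r-1)},\qquad\nu=\lambda-\mu+(r-1)\bar\varpi .$$
Then $\alpha^\vee(\nu)=0$. The complex $\mathcal S\otimes V\otimes\cO(\nu)$ is an iterated extension of shifted line bundles. Exactly one of them is $\cO(\lambda)$, namely the product of the lowest weights, and all the others have larger height. The exact functor $C$ kills the others by the choice of $\lambda$. It kills the whole complex by Corollary~\ref{cor:vanish}. Hence $C(\cO(\lambda))=0$, a contradiction.

The second statement of the theorem follows from Corollary~\ref{cor:springer}. Indeed, an odd unitary factor forces $|\Gamma|$ to be even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
By Corollary~\ref{cor:springer}, a representation of $\check G^I$ defines a vector bundle on $\cY$. Let $\Zent^I$ send it to the image of this bundle under $F$. By Proposition~\ref{prop:F}, $\Zent^I$ is exact and monoidal, and $\Zent^I\circ\Res\cong\Zent$.

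Let $\Lambda=\Qell$. Every representation of $\check G^I$ is a direct summand of a restriction. So it suffices to show that $\cF=\av(\Zent(V))$ is tilting for $V\in\Rep(\check G)$. This amounts to the vanishing of $\Hom(\Delta_w^\IW,\cF[i])$ and $\Hom(\cF,\nabla_w^\IW[i])$ for all $w$ and all $i>0$.

By centrality, $\cF\star\Delta_s\cong\cF\cong\cF\star\nabla_s$ for simple reflections $s\in\Wfin$. By (a) and (e), the two groups therefore depend only on the double coset $\Wfin w\Wfin$. We may thus take $\Delta^\IW_w=\sJ_{-\lambda}$ in the first and $\nabla_w^\IW=\sJ_\lambda$ in the second, with $\lambda$ dominant. By Theorem~\ref{thm:main}, they become
$$H^i(\cY,V\otimes\cO(\lambda))\qquad\text{and}\qquad H^i(\cY,V^*\otimes\cO(\lambda)).$$
These vanish for $i>0$, because $\check G^I$ is linearly reductive and dominant line bundles on the Springer resolution have no higher cohomology \cite[Theorem 2.4]{Bro}.
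\end{proof}

\end{document}
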